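\documentclass[a4paper,11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\CH}{\mathrm{CH}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\title{The Fourier--Mukai kernel, Chern numbers\\ and the elliptic genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct a trace and an index for correspondences that respect a divisor class. With them we determine which Chern numbers divisible by $c_1^{n-5}$ are derived invariants of smooth complex projective $n$-folds. In dimension at most five this classifies all derived invariant Chern numbers: they are those given by the elliptic genus.
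\end{abstract}

\section*{Introduction}

Markarian \cite{Ma} deduced the Riemann--Roch theorem from the Hochschild complexes of a variety, and explained the Todd class as an invariant volume form. Hochschild homology with its pairing depends only on the derived category (see \cite{Ca,Ra}). Its identification with differential forms, and so the Todd class, depends on the variety. This leads to a question: which of the numbers that enter the Riemann--Roch formula does the derived category remember?

There is an upper bound. Classical flops are derived equivalences \cite{BO,Kaw}, and by a theorem of Totaro \cite{To} the Chern numbers preserved by classical flops are those given by the complex elliptic genus. We prove that this bound is attained in dimension at most five. More generally, \emph{in every dimension $n$ the numbers}
\begin{equation}
c_1^n,\quad c_1^{n-2}c_2,\quad c_1^{n-3}c_3,\quad c_1^{n-4}c_4,\quad c_1^{n-4}c_2^2,\quad c_1^{n-5}c_5
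\label{list}
\end{equation}
\emph{are derived invariants, and the only other monomial divisible by $c_1^{n-5}$, namely $c_1^{n-5}c_2c_3$, is not.} No hypothesis is made on the canonical class or on the equivalence. In particular, derived equivalent fourfolds are complex cobordant, and derived equivalent fivefolds have the same elliptic genus. Derived equivalent sixfolds have the same elliptic genus as soon as they have the same $\chi(\Oc)$. These are Theorems \ref{main} and \ref{ell}.

The Euler number is a derived invariant because Hochschild homology is. The invariance of the signature was found only recently \cite{An,Ab2}. The other known cases come mostly from Hodge numbers, whose invariance is a conjecture attributed to Kontsevich; see \cite{PS,Ab1,An} for dimension at most four. For fivefolds the results of \cite{Ab2,Ab3} leave one parameter of the Hodge diamond undetermined, and by \cite{LW} this parameter is itself a Chern number. Finally, $K$-equivalent varieties have the same elliptic genus \cite{BL,Wa}, which by \cite{Kaw} covers varieties of general type.

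When a multiple of $\pm K_X$ is base point free, one can cut by its sections and reduce $c_1^kc_{n-k}$ to Euler numbers, following Toda \cite{Td}. In general there are no sections to cut by. What remains is Kawamata's observation \cite{Kaw} that the two canonical classes agree on the support of the kernel. This support generates an equivalence relation which need not have a quotient, since its special classes can be infinite chains of subvarieties.

Section \ref{calc} provides a substitute for the missing quotient. We consider correspondences on whose supports two divisor classes agree. On a subcategory of small objects we construct a trace, which resembles the Hattori--Stallings trace of a group algebra and takes its values through the Chern classes of MacPherson \cite{Mac}. The trace gives an index, as for Fredholm operators. Computing one index in two ways gives an equality of Chern numbers.

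Section \ref{chern} applies this to the Chern character of a Fourier--Mukai kernel. The quotient theorem of Campana and Koll\'ar gives a common base over which the equivalence is generically defined. (For bases given by pluricanonical or Albanese maps compare \cite{Td,LO}.) The index takes care of the rest when the general fibres have dimension at least two. Fibres of dimension at most one are treated by $p$-adic integration, in the manner of \cite{Ba,GWZ}. The number $c_1^{n-4}c_2^2$ comes from the Todd class.

We do not settle whether the elliptic genus is a derived invariant in all dimensions. In particular, our method gives nothing new for varieties of dimension at least six with $c_1=0$.

\subsection*{Notations}
\noindent
Varieties are irreducible and defined over $\C$. By $\D(X)$ we denote the bounded derived category of coherent sheaves; equivalences are exact and $\C$-linear.

\smallskip\noindent
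A \emph{Chern number} of $n$-folds is a rational polynomial of degree $n$ in the Chern classes of the tangent bundle.

\smallskip\noindent
$p_1$ and $p_2$ are the projections of a product, or of a subset of a product.

\smallskip\noindent
$\CH(W)$ is the sum of the Chow groups of $W$ in all dimensions. Chow groups, cohomology and constructible functions have rational coefficients. The supertrace is denoted by $\str$.

\smallskip\noindent
Constructible functions are pushed forward by integrating over the fibres against the Euler characteristic. By $c_*$ we denote the transformation of \cite{Mac} from constructible functions to Chow groups. It commutes with proper push-forward, and $c_*(1_X)=c(T_X)\cap[X]$ for smooth $X$.

\section{A calculus of balanced correspondences}\label{calc}

\subsection{Marked spaces}

A \emph{marked space} is a reduced projective scheme with a numerical class $\lambda$ of $\Q$-line bundles. A morphism is \emph{marked} if it pulls back $\lambda$ to $\lambda$. A closed subset of a product of two marked spaces is \emph{balanced} if the two classes agree numerically on it; it is then a marked space itself. Numerical equivalence can be tested after a surjective pull-back. Hence the image of a balanced set under a product of marked morphisms is balanced.

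\begin{definition}
The \emph{rank} $\rk V$ of a marked variety $V$ is the least $r$ for which there are marked morphisms of marked varieties $V\leftarrow V'\to S$, the first one surjective, with $\dim S=r$. The rank of a marked space is the largest rank of its components.
\end{definition}

A marked morphism $V_1\to V_2$ gives $\rk V_1\leqslant\rk V_2$, as one sees by taking a component of a fibre product. If the morphism is surjective, the ranks are equal.

Throughout this section we fix an integer $k\geqslant1$. For a constructible function $\rho$ on a marked space put
\[
I_k(\rho)=\deg\bigl(\lambda^k\cap c_*(\rho)\bigr).
\]
This number does not change when $\rho$ is pushed forward by a marked morphism. For smooth $X$ of dimension $n$ we have $I_k(1_X)=\int_X\lambda^kc_{n-k}$.

A closed subset of a marked space is \emph{negligible} if $\lambda^k\cdot T=0$ for all its $k$-dimensional subvarieties $T$. By the projection formula, negligible sets are stable under images and preimages by marked morphisms, and sets of rank less than $k$ are negligible. Finite unions of negligible sets are negligible. We say \emph{almost all} for ``all outside a negligible closed set''. Two constructible functions which agree at almost all points have the same $I_k$.

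\begin{lemma}\label{cut}
Let $V$ be a balanced subvariety of a product, and suppose that $\dim V>\dim p_1(V)$. Then $\rk p_1(V)<\dim p_2(V)$.
\end{lemma}

\begin{proof}
Let $H$ be a hyperplane section of $p_2(V)$. Every fibre of $V\to p_1(V)$ has positive dimension and is embedded by $p_2$, so it meets $p_2^{-1}(H)$. Thus some component of $p_2^{-1}(H)$ maps onto $p_1(V)$. This component also maps to $H$.
\end{proof}

A marked variety $S$ is \emph{admissible} if $\dim S=\rk S\leqslant k+1$. We use the same word for finite disjoint unions of such varieties.

\begin{lemma}\label{finite}
Let $A$ be a marked space, $S$ admissible and $C\subset A\times S$ balanced. Then the fibres of $C\to A$ are finite over almost all points of $A$.
\end{lemma}

\begin{proof}
The points with infinite fibre form a closed set. Suppose that it contains a $k$-dimensional variety $T$ with $\lambda^k\cdot T\neq0$, so that $\rk T=k$. Choose a subvariety $V\subset C$ with $p_1(V)=T$ and $\dim V>k$. Then $\rk p_2(V)=\rk V=k$, while $\dim p_2(V)>k$ by Lemma \ref{cut}. So $p_2(V)$ is a component of $S$ of dimension $k+1$ and rank $k$, which is impossible.
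\end{proof}

\subsection{Correspondences}

Let $E,E',E''$ be smooth projective, possibly disconnected. For closed sets $W\subset E\times E'$ and $W'\subset E'\times E''$, let $W'\circ W$ be the image of $W\times_{E'}W'$ in $E\times E''$. Refined intersection and push-forward give an associative composition $\CH(W')\otimes\CH(W)\to\CH(W'\circ W)$, see \cite[Chapters 8, 16]{Fu}. If $W$ and $W'$ are balanced, so is $W'\circ W$.

\begin{definition}
The objects of the additive category $\Mc$ are the smooth marked spaces, and
\[
\Hom_\Mc(E,E')=\varinjlim_{W}\CH(W),
\]
where $W$ runs over the balanced subsets of $E\times E'$. For a marked space $B$, the objects of $\Mc_B$ are the smooth projective $E$ with a morphism to $B$, and $\Hom_{\Mc_B}(E,E')=\CH(E\times_BE')$.
\end{definition}

Pulling back $\lambda$ gives a functor $\Mc_B\to\Mc$. The category $\Mc_B$ is an ungraded version of that of \cite{CoH}. Cycles of all dimensions have to be allowed, because the Chern character of a kernel is not homogeneous.

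Since $E'$ is smooth, the Borel--Moore class of $\gamma\in\CH(W)$ is a morphism
\begin{equation}
Rp_{2*}\Q_W\to\bigoplus_j\Q_{E'}[2j].
\label{bm}
\end{equation}
Let $A'\subset E'$ and $A\subset E$ be closed sets with $p_1(W\cap p_2^{-1}A')\subset A$. Restricting \eqref{bm} to $A'$ we get a map preserving parity,
\begin{equation}
\gamma_*\colon H^*(A)\to H^*(W\cap p_2^{-1}A')\to H^*(A').
\label{act}
\end{equation}
It is the limit, over open neighbourhoods of $A$ and $A'$, of the usual maps $x\mapsto p_{2*}(p_1^*x\cap\gamma)$. Hence it is compatible with composition and with enlarging $W$, and the diagonal acts by restriction.

In particular, $E\mapsto H^*(E_b)$ is a functor on $\Mc_B$ for every $b\in B$. An endomorphism $\gamma$ in $\Mc_B$ gives a constructible function on $B$,
\[
\rho_\gamma(b)=\str\bigl(\gamma_*\mid H^*(E_b)\bigr).
\]

\subsection{The trace}

Let $\Sc\subset\Mc$ be the full subcategory of those $E$ which have a marked morphism to an admissible space. We fix one such morphism $h\colon E\to S$ for each object, and write $E_s$ for its fibres. Let $\Sc_B\subset\Mc_B$ be the preimage of $\Sc$.

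\begin{lemma}\label{factor}
If $W\subset E\times E'$ is balanced and $\rk W\leqslant k+1$, then every $\gamma\in\CH(W)$ factors through an object of $\Sc$. If $W\subset E\times_BE'$, then $\gamma$ factors in $\Mc_B$ through an object of $\Sc_B$.
\end{lemma}

\begin{proof}
We may assume that $\gamma$ is the class of a variety $V$. Choose $V\leftarrow N\to S$ computing $\rk V$, with $N$ smooth. By minimality $N\to S$ is surjective, so $\rk S=\rk V=\dim S$ and $N\in\Sc$. Choose a cycle $\zeta$ on $N$ which pushes forward to $[V]$. Then $\gamma$ is the composition of pull-back along $N\to E$, multiplication by $\zeta$ and push-forward along $N\to E'$.
\end{proof}

Let $\gamma\colon E\to E'$ be a morphism of $\Sc$ represented on $W$, and let $C$ be the image of $W$ in $S\times S'$. By Lemma \ref{finite}, for almost all $s'\in S'$ there are only finitely many $s$ with $(s,s')\in C$. For such $s'$ apply \eqref{act} with $A'=E'_{s'}$ and with $A$ the disjoint union of the corresponding $E_s$. We obtain \emph{matrix entries}
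\[
\gamma_{s's}\colon H^*(E_s)\to H^*(E'_{s'}),
\]
which we set equal to zero for $(s,s')\notin C$. Another representative of $\gamma$ has the same entries for almost all $s'$. For $\gamma'\colon E'\to E''$ and almost all $s''$ we have
\begin{equation}
(\gamma'\gamma)_{s''s}=\sum_{s'}\gamma'_{s''s'}\gamma_{s's}.
\label{mat}
\end{equation}
Stratify the locus in $S'$ where $C$ has finite fibres, so that over each stratum $C$ is a finite \'etale cover. On these covers the entries are the stalks of a morphism from the pull-back of $\bigoplus R^ih_*\Q$ to that of $\bigoplus R^ih'_*\Q$. So supertraces of entries, and of their products, are constructible functions. We extend them by zero over negligible sets.

\begin{definition}
The \emph{trace} of an endomorphism $\gamma$ in $\Sc$ is
\[
t(\gamma)=I_k(s\mapsto\str\gamma_{ss}).
\]
\end{definition}

\begin{prop}\label{trace}
\begin{enumerate}
\item For $\gamma\colon E\to E'$ and $\gamma'\colon E'\to E$ in $\Sc$ one has $t(\gamma'\gamma)=t(\gamma\gamma')$.
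\item For an endomorphism $\gamma$ in $\Sc_B$ one has $t(\gamma)=I_k(\rho_\gamma)$.
\end{enumerate}
\end{prop}

\begin{proof}
{\bf 1.} On $C$ consider the function
\[
\psi(s,s')=\str(\gamma'_{ss'}\gamma_{s's})=\str(\gamma_{s's}\gamma'_{ss'}).
\]
By Lemma \ref{finite} both projections of $C$ have finite fibres over almost all points. By \eqref{mat} the two push-forwards of $\psi$ agree at almost all points with the functions defining $t(\gamma'\gamma)$ and $t(\gamma\gamma')$. So both numbers equal $I_k(\psi)$.

{\bf 2.} Let $a\colon E\to B$ be the structure morphism and $W=E\times_BE$. The image $\Sigma$ of $E$ in $B\times S$ is balanced. For almost all $s$, the set $W\cap p_2^{-1}(E_s)$ is a finite disjoint union of closed sets $W\cap(E_{s_1}\times E_s)$. The piece with $s_1=s$ is $E_s\times_BE_s$. On this piece the degree zero part of \eqref{bm} defines an endomorphism $\kappa_s$ of the complex $Ra_*\Q_{E_s}$ on $B$, which induces the degree zero part of $\gamma_{ss}$ on hypercohomology.

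Let $\psi(b,s)$ be the supertrace of $\kappa_s$ on the stalk $H^*(E_b\cap E_s)$. This is the supertrace of a diagonal entry of $\gamma$ with respect to $E\to\Sigma$, so $\psi$ is a constructible function on $\Sigma$. The supertrace of an endomorphism of a constructible complex on hypercohomology is the integral, against the Euler characteristic, of its supertraces on stalks. Hence the push-forward of $\psi$ to $S$ equals $\str\gamma_{ss}$ for almost all $s$.

On the other hand, for almost all $b$ the fibre $\Sigma_b$ is finite by Lemma \ref{finite}, and $\kappa_s$ is defined for every $s\in\Sigma_b$. Then $E_b$ is the disjoint union of the sets $E_b\cap E_s$, and the stalks of the $\kappa_s$ are the diagonal blocks of the degree zero part of $\gamma_*$ on $H^*(E_b)$. So the push-forward of $\psi$ to $B$ equals $\rho_\gamma$ at almost all points. Thus $t(\gamma)=I_k(\psi)=I_k(\rho_\gamma)$.
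\end{proof}

\subsection{The index}

We now replace $\Mc,\Sc,\Mc_B,\Sc_B$ by their idempotent completions. For an object $N=(E,e)$ of $\Sc$ put $t(N)=t(e)$. By Proposition \ref{trace} this is additive and depends only on the isomorphism class of $N$. For an object $N=(E,e)$ of $\Mc_B$ the function $\rho_N=\rho_e$ has the same two properties, and
\begin{equation}
t(N)=I_k(\rho_N)\qquad\text{for }N\in\Sc_B.
\label{tN}
\end{equation}

Let $\varphi\colon E\to E'$ be a morphism of $\Mc$ which is invertible \emph{modulo $\Sc$}, that is, modulo morphisms factoring through $\Sc$. Write $\varphi'\varphi+ba=1$ with $a\colon E\to N$ and $N\in\Sc$. Then $(\varphi,a)\colon E\to E'\oplus N$ is a split monomorphism. Its cokernel $M$ is zero modulo $\Sc$, so $M$ belongs to $\Sc$. For any $a\colon E\to N$ with $N\in\Sc$ and $(\varphi,a)$ split injective, put
\[
\ind\varphi=t(M)-t(N).
\]
This does not depend on $a$: given a second choice $a'$, the cokernel of $(\varphi,a,a')$ is isomorphic to both $M\oplus N'$ and $M'\oplus N$. It depends only on $\varphi$ modulo $\Sc$, because $(\varphi+b'a',a,a')$ and $(\varphi,a,a')$ differ by an automorphism of the target.

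\begin{theorem}\label{index}
Let $X$ and $Y$ be smooth marked varieties, and let $Z\subset X\times Y$ be a balanced set mapping onto both factors, with transpose $Z^t$. Suppose that $u\in\CH(Z)$ and $v\in\CH(Z^t)$ satisfy
\begin{equation}
vu=[\Delta_X]\ \text{ in }\CH(Z^t\circ Z),\qquad uv=[\Delta_Y]\ \text{ in }\CH(Z\circ Z^t).
\label{inv}
\end{equation}
Suppose also that there are marked morphisms of smooth marked varieties
\[
X\xleftarrow{\ \mu\ }\hat X\xrightarrow{\ f\ }B\xleftarrow{\ g\ }\hat Y\xrightarrow{\ \nu\ }Y
\]
and dense open sets $X^1,Y^1,B^1$ with the following properties.
\begin{enumerate}
\item The morphisms $\mu$ and $\nu$ are isomorphisms over $X^1$ and $Y^1$, and $\mu^{-1}X^1=f^{-1}B^1$, $\nu^{-1}Y^1=g^{-1}B^1$.
\item $Z\cap(X^1\times Y)=Z\cap(X\times Y^1)\subset X^1\times_BY^1$.
\item $\rk(B\setminus B^1)\leqslant k+1$.
\end{enumerate}
Then $I_k(1_X)=I_k(1_Y)$.
\end{theorem}

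\begin{proof}
We use the following remark several times. Let a balanced set $W$ have a marked morphism to $B$. A class in $\CH(W)$ which vanishes over $B^1$ comes from the preimage of $B\setminus B^1$, which has rank at most $k+1$. So Lemma \ref{factor} applies to this class.

In $\Mc_X$ we have $\mu_*\mu^*=1$, so $\hat X\cong X\oplus X^\perp$. The projector $1-\mu^*\mu_*$ vanishes over $B^1$, hence $X^\perp\in\Sc_X$. By \eqref{tN},
\[
t(X^\perp)=I_k(\mu_*1_{\hat X}-1_X)=I_k(1_{\hat X})-I_k(1_X).
\]
The same holds for $Y$. As $u$ is an isomorphism in $\Mc$, we obtain
\begin{equation}
\begin{split}
\ind(\nu^*u\mu_*)&=t(Y^\perp)-t(X^\perp)\\
&=I_k(1_{\hat Y})-I_k(1_{\hat X})-I_k(1_Y)+I_k(1_X).
\end{split}
\label{ind1}
\end{equation}

Next restrict $u$ and $v$ to $X^1\times_BY^1$ and its transpose, and extend them in any way to morphisms $\hat u\colon\hat X\to\hat Y$ and $\hat v\colon\hat Y\to\hat X$ of $\Mc_B$. By \eqref{inv} and the second property, $1-\hat v\hat u$ and $1-\hat u\hat v$ vanish over $B^1$. So $\hat u$ is invertible modulo $\Sc_B$, and the construction of its index can be carried out in $\Mc_B$. It gives $\hat Y\oplus N\cong\hat X\oplus M$ in $\Mc_B$, with $M,N\in\Sc_B$. By \eqref{tN},
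\begin{equation}
\ind\hat u=I_k(\rho_M-\rho_N)=I_k(g_*1_{\hat Y}-f_*1_{\hat X})=I_k(1_{\hat Y})-I_k(1_{\hat X}).
\label{ind2}
\end{equation}

Finally, $\hat u$ and $\nu^*u\mu_*$ are both represented on the balanced set
\[
(\hat X\times_B\hat Y)\cup(\mu\times\nu)^{-1}(Z),
\]
and they agree on its part $X^1\times_BY^1$ lying over $B^1$. So they are equal modulo $\Sc$ and have the same index. Now compare \eqref{ind1} with \eqref{ind2}.
\end{proof}

\section{Chern numbers of Fourier--Mukai partners}\label{chern}

\subsection{The kernel}

From now on $X$ and $Y$ are smooth projective varieties with an equivalence $\D(X)\simeq\D(Y)$. They have the same dimension $n$. We mark them by their canonical classes.

We collect the standard facts that we need. For the first two see \cite{Or}, \cite{Kaw} and \cite[Chapter 5 and \S6.1]{Hu}. The third is the Riemann--Roch theorem with supports \cite[Chapter 18]{Fu}, applied to the two convolutions of $P$ and $Q$.

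\begin{theorem}\label{FM}
\begin{enumerate}
\item The equivalence and its inverse are given by kernels $P$ and $Q$, whose convolutions are $\Oc_{\Delta_X}$ and $\Oc_{\Delta_Y}$. Their supports are $Z$ and $Z^t$, where $Z\subset X\times Y$ maps onto both factors with connected fibres.
\item There is an isomorphism $\theta\colon P\otimes p_1^*\omega_X\to P\otimes p_2^*\omega_Y$, and $Z$ is balanced.
\item The classes $u=\ch(P)\td(Y)\in\CH(Z)$ and $v=\ch(Q)\td(X)\in\CH(Z^t)$, where $\ch$ is the localized Chern character, satisfy \eqref{inv}.
\end{enumerate}
\end{theorem}

Here are our main results.

\begin{theorem}\label{main}
For $n\leqslant4$ every Chern number is a derived invariant. For $n\geqslant5$ a Chern number divisible by $c_1^{n-5}$ is a derived invariant if and only if the coefficient of $c_1^{n-5}c_2c_3$ in it is zero.
\end{theorem}

\begin{theorem}\label{ell}
\begin{enumerate}
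\item For $n\leqslant5$ a Chern number is a derived invariant if and only if it factors through the complex elliptic genus. In particular, all the numbers $\chi(X,\Omega^i_X\otimes\omega_X^m)$ are derived invariants.
\item Derived equivalent sixfolds have the same elliptic genus if and only if they have the same $\chi(\Oc)$.
\end{enumerate}
\end{theorem}

We deduce them from Propositions \ref{big}, \ref{small} and \ref{todd}, which are proved in the following subsections.

\begin{proof}[Proof of Theorems \ref{main} and \ref{ell}]
The Euler number $c_n$ is a derived invariant. Propositions \ref{big} and \ref{small} show that $c_1^{n-j}c_j$ is one for $j\leqslant5$, $j<n$. Proposition \ref{todd} and the formula
\[
720\td_4=-c_1^4+4c_1^2c_2+3c_2^2+c_1c_3-c_4
\]
then give $c_1^{n-4}c_2^2$. So those of the numbers \eqref{list} which make sense in dimension $n$ are derived invariants. For $n\leqslant4$ there are no other monomials.

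By \cite[Theorem 4.1]{To}, the quotient of the rational complex cobordism ring by classical flops of smooth projective varieties is $\Q[x_1,x_2,x_3,x_4]$, $\deg x_i=i$, and the quotient map is the elliptic genus. Classical flops are derived equivalences \cite{BO,Kaw}, so every derived invariant Chern number factors through this quotient. In degree five the quotient has dimension six, while there are seven monomials. This proves the first part of Theorem \ref{ell}; the numbers $\chi(X,\Omega^i_X\otimes\omega_X^m)$ form the twisted $\chi_y$-genus, a specialization of the elliptic genus \cite{To}.

It follows also that there are derived equivalent fivefolds $X_5,Y_5$ which differ in $c_2c_3$ and in no other monomial. For their products with $(\mathbb P^1)^{n-5}$ the difference of the numbers $c_1^{n-5}c_2c_3$ is $2^{n-5}(n-5)!$ times the difference of the numbers $c_2c_3$. This proves Theorem \ref{main}.

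In degree six the quotient has dimension nine. The six numbers \eqref{list}, $c_6$ and the signature \cite{An,Ab2} are derived invariants, and $\chi(\Oc)$ is invariant under flops. Modulo $c_1$ and $c_6$ the signature and $\chi(\Oc)$ are
\[
\tfrac1{945}(10c_2^3-72c_2c_4+62c_3^2),\qquad\tfrac1{60480}(10c_2^3-9c_2c_4-c_3^2).
\]
So these nine numbers are linearly independent, and they determine the elliptic genus.
\end{proof}

\subsection{The common base}

We use the following case of the theorem of Campana and Koll\'ar (\cite{Cam}, \cite[Theorem IV.4.16]{Ko2}). Let $X$ be a normal projective variety, and let $Z\subset X\times Y$ be closed, with connected fibres $Z_y\subset X$. Call two points of $X$ equivalent if they are joined by a chain of sets $Z_y$. Then there are a dense open $X^\circ\subset X$ and a proper surjective morphism $X^\circ\to B^\circ$ each fibre of which is a whole equivalence class.

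\begin{prop}\label{base}
There are dense open sets $X^\circ\subset X$ and $Y^\circ\subset Y$, a smooth affine variety $B^\circ$, and smooth projective morphisms $f\colon X^\circ\to B^\circ$ and $g\colon Y^\circ\to B^\circ$ with connected fibres, such that the following holds.
\begin{enumerate}
\item The sets $Z\cap(X^\circ\times Y)$ and $Z\cap(X\times Y^\circ)$ coincide and lie in $X^\circ\times_{B^\circ}Y^\circ$.
\item The restriction $P^\circ$ of $P$ to $X^\circ\times Y^\circ$ has $\End P^\circ=\Oc(B^\circ)$. The generic fibres of $f$ and $g$ are derived equivalent over $\C(B^\circ)$.
\item For some $r>0$ the bundles $\omega^r_{X^\circ}$ and $\omega^r_{Y^\circ}$ are trivial.
\item There are smooth projective compactifications $\tilde X,\tilde Y,B$ of $X^\circ,Y^\circ,B^\circ$, with simple normal crossing boundaries, on which the given maps extend to
\[
X\xleftarrow{\ \mu\ }\tilde X\xrightarrow{\ f\ }B\xleftarrow{\ g\ }\tilde Y\xrightarrow{\ \nu\ }Y.
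\]
For any $r>0$ and any trivializations $\alpha,\alpha'$ of $\omega^r_{X^\circ},\omega^r_{Y^\circ}$ there are numerically equivalent $\Q$-divisors $\Lambda,\Lambda'$ supported on $B\setminus B^\circ$ with
\[
\mu^*\dv\alpha=rf^*\Lambda,\qquad\nu^*\dv\alpha'=rg^*\Lambda'.
\]
\end{enumerate}
The same holds for every dense affine open subset of $B^\circ$.
\end{prop}

\begin{proof}
{\bf 1.} Let $f$ be given by the quotient theorem. Put $Z^\circ=Z\cap p_1^{-1}X^\circ$ and $Y^\circ=p_2(Z^\circ)$. Each $Z_y$ lies in one equivalence class. Hence $Z^\circ=Z\cap p_2^{-1}Y^\circ$, the set $Y^\circ$ is open, and $fp_1$ is constant on the fibres of $Z^\circ\to Y^\circ$. The image of $Z^\circ$ in $Y^\circ\times B^\circ$ is therefore proper and bijective over the normal variety $Y^\circ$, so it is the graph of a morphism $g$. This morphism is proper because $Z^\circ$ is proper over $B^\circ$. Its fibres are connected because those of $f$ and of $Z\to X$ are. Now shrink $B^\circ$ to make it affine and to make everything smooth.

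{\bf 2.} The restrictions of $P$ and $Q$ are still mutually inverse kernels. Convolution with $P^\circ$ is an equivalence $\D(X^\circ\times X^\circ)\to\D(X^\circ\times Y^\circ)$ which takes $\Oc_\Delta$ to $P^\circ$ and is linear over functions on the first factor. Hence $\Oc(B^\circ)=\Oc(X^\circ)\to\End P^\circ$ is an isomorphism, and so is $\Oc(B^\circ)=\Oc(Y^\circ)\to\End P^\circ$. If $p_1^*f^*\phi$ and $p_2^*g^*\phi'$ act equally on $P^\circ$, their difference vanishes on $Z^\circ$, and so $\phi=\phi'$. Thus the equivalence $\D(X^\circ)\to\D(Y^\circ)$ is $\Oc(B^\circ)$-linear. The derived categories of the generic fibres are obtained by inverting the nonzero elements of $\Oc(B^\circ)$, so they are equivalent over $\C(B^\circ)$.

{\bf 3.} The pairs of points joined by chains of length $m$ form the closed set $(Z^t\circ Z)^{\circ m}\subset X\times X$, which is balanced. These countably many sets cover the irreducible variety $X^\circ\times_{B^\circ}X^\circ$, so one of them contains its closure $R$. Thus $R$ is balanced. Restricting to $\{x\}\times X_b$ for $x\in X_b$, we see that the fibres of $f$ have numerically trivial canonical class. By \cite{Be} the canonical bundle of the generic fibre is torsion, and it remains to shrink $B^\circ$. The fibres of $g$ are the equivalence classes for $Z^t$, so the same argument applies to $Y$.

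{\bf 4.} Choose $B$ so that the maps from $B^\circ$ to the Hilbert schemes of $X$ and $Y$ extend to $B$. Let $\mathcal X\subset X\times B$ be the resulting flat family; it is the closure of the graph of $f$. By flatness $X^\circ\times_{B^\circ}X^\circ$ is dense in $\mathcal X\times_B\mathcal X$, which therefore maps into $R$. So $K_X$ is numerically trivial on every fibre of $\mathcal X\to B$.

Let $X'$ be the normalization of $\mathcal X$. It is equidimensional over $B$, with connected fibres. The pull-back of $\dv\alpha$ to $X'$ is supported over $B\setminus B^\circ$. Let $\Lambda$ be the largest $\Q$-divisor such that this pull-back equals $rf^*\Lambda+F$ with $F\geqslant0$. Suppose that $F$ has a component, lying over a prime divisor $D\subset B$. By maximality some other component of $f^{-1}(D)$ does not occur in $F$. So the fibre over a general point of $D$ meets $F$ without being contained in it. Being connected, it contains an irreducible curve with the same property. On this curve $K_X$ has positive degree, a contradiction. Hence $F=0$.

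Let $\tilde X$ be a log resolution of $X'$ which does not change $X^\circ$, and construct $\tilde Y$ and $\Lambda'$ in the same way. The closure of $Z^\circ$ in $\tilde X\times_B\tilde Y$ maps to the balanced set $Z$ and onto $B$. Hence $\Lambda$ and $\Lambda'$ are numerically equivalent.
\end{proof}

Let $d=n-\dim B$ be the dimension of the general fibres. We mark $B$ by the class of $\Lambda$, and $\tilde X,\tilde Y$ by $\mu^*K_X,\nu^*K_Y$. The four morphisms above are then marked.

\subsection{The total Chern class}

\begin{prop}\label{big}
If $j<n$ and $j\leqslant d+3$, then $X$ and $Y$ have the same number $c_1^{n-j}c_j$.
\end{prop}

\begin{proof}
We verify the hypotheses of Theorem \ref{index} for $k=n-j$. Let $\tilde Z$ be the preimage of $Z$ in $\tilde X\times\tilde Y$, and let $\Gamma$ be its image in $B\times B$. The set $\Gamma$ is balanced. Over $B^\circ$, for either projection, it coincides with the diagonal; in particular it contains $\Delta_B$. The maps $\tilde Z\to\tilde X\to B$ and $\tilde Z\to\tilde Y\to B$ have connected fibres, and hence so do both projections of $\Gamma$. Let $B^1\supset B^\circ$ be the open set of those $b$ over which both projections of $\Gamma$ have finite fibres. For $b\in B^1$ both fibres consist of the point $(b,b)$.

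We claim that
\begin{equation}
\rk(B\setminus B^1)\leqslant\dim B-2.
\label{rank}
\end{equation}
Only a component $D$ of codimension one needs an argument. One of the projections, say $p_1$, has infinite fibres over all of $D$. Choose a subvariety $V\subset\Gamma$ with $p_1(V)=D$ and $\dim V>\dim D$. As $D$ does not meet $B^\circ$, neither does $p_2(V)$. Lemma \ref{cut} gives $\rk D<\dim p_2(V)\leqslant\dim B-1$, which proves \eqref{rank}. Since $\dim B-2=n-d-2\leqslant k+1$, the third hypothesis holds.

Let $x,x'\in\tilde X$ satisfy $\mu(x)=\mu(x')$ and $f(x)=b\in B^1$. Choose $y$ with $(x,y)\in\tilde Z$. Then $g(y)=b$, and $(x',y)\in\tilde Z$ gives $f(x')=b$. So $f^{-1}B^1=\mu^{-1}X^1$ for an open set $X^1\subset X$, and $f$ descends to a proper morphism $X^1\to B^1$. In the same way we get $Y^1\to B^1$. The second hypothesis holds by the definition of $B^1$.

Let $\hat X$ be a resolution of the closure in $X\times B$ of the graph of $X^1\to B^1$, chosen to be an isomorphism over $X^1$. By properness the preimage of $B^1$ in $\hat X$ is $X^1$. Mark $\hat X$ by the pull-back of $K_X$. Then $\hat X\to B$ is marked, as one sees on a variety dominating both $\hat X$ and $\tilde X$. Constructing $\hat Y$ in the same way we obtain the first hypothesis.
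\end{proof}

This covers all $j\leqslant5$ when $d\geqslant2$.

\begin{prop}\label{small}
If $d\leqslant1$, then $X$ and $Y$ have the same numbers $c_1^{n-j}c_j$ for all $j$.
\end{prop}

\begin{proof}
Suppose first that $d=1$. The generic fibres are derived equivalent curves of genus one. By \cite[Lemmas 2.3, 2.4]{AKW} they are torsors under one elliptic curve, and each is isomorphic to $\mathrm{Pic}^e$ of the other for some $e$. In particular each has a morphism to the other. After shrinking, $X^\circ$ and $Y^\circ$ are torsors under an elliptic scheme $J\to B^\circ$, there are $B^\circ$-morphisms $X^\circ\to Y^\circ\to X^\circ$, and $J$ has a nowhere vanishing invariant differential $\eta$. If $d=0$, then $X^\circ=Y^\circ=B^\circ$, and we put $J=B^\circ$ and $\eta=1$. In both cases we may assume that $B^\circ$ has a volume form $\beta$. We take $r=1$, and for $\alpha$ and $\alpha'$ the forms $\eta\wedge\beta$ on $X^\circ$ and $Y^\circ$.

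In these trivializations $\theta$ restricts to an automorphism of $P^\circ$. By Proposition \ref{base} it is multiplication by a unit $\phi\in\Oc(B^\circ)$. Take a component of $Z$ dominating $B^\circ$, and a cohomology sheaf of $P$ whose support contains it. The pull-back of this sheaf to the normalization of the component is, modulo torsion, locally free of positive rank in codimension one. The determinant of the isomorphism induced by $\theta$ shows that there $p_1^*\dv\alpha=p_2^*\dv\alpha'+\dv\phi$. Hence
\begin{equation}
\Lambda=\Lambda'+\dv\phi.
\label{phi}
\end{equation}

Spread all the data out over a finitely generated ring $A\subset\C$, smooth over $\mathbb Z$, so that smoothness, normal crossings and the equalities of divisors persist. We are free to enlarge $A$ so that a given complex point becomes a section. Every homomorphism $A\to\mathbb F_q$ lifts to the Witt vectors $W(\mathbb F_q)$; let $L$ be their field of fractions. Local generators of $\omega_X$ on the model define a finite measure $m_X$ on $X(L)$, in which every residue disc has volume $q^{-n}$. The complement of $X^\circ(L)$ has measure zero, and on $X^\circ(L)$ we have $m_X=|\alpha|/f^*|\Lambda|$, where $|\Lambda|$ is the absolute value of a local equation of $\Lambda$. By Fubini's theorem
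\[
f_*m_X=w_X\,\frac{|\beta|}{|\Lambda|},\qquad w_X(b)=\int_{X_b(L)}|\eta|.
\]
For $b\in B^\circ(L)$ the torsors $X_b$ and $Y_b$ are either both without $L$-points or both trivial. So $w_X=w_Y$, and \eqref{phi} gives
\[
f_*m_X=|\phi|^{-1}g_*m_Y.
\]
Thus $|g^*\phi|^{-1}$ is integrable on $Y(L)$. If $\phi$ were not constant, then near some point of $Y$ the function $g^*\phi$ would be a unit times a positive power of a coordinate. The integral over the residue disc of this point would diverge. So $\phi$ is constant, we may assume that it is a unit of $A$, and
\begin{equation}
f_*m_X=g_*m_Y.
\label{meas}
\end{equation}

Write $K_{\tilde X/X}=\sum(a_i-1)D_i$, where the $D_i$ are the components of $\tilde X\setminus X^\circ$ and $a_i\geqslant1$. Let $D_I^\circ$ be the set of points lying on $D_i$ exactly for $i\in I$. Following \cite{Al,FLNU} consider the function on $\tilde X$
\[
\sigma_X=\sum_I\Bigl(\prod_{i\in I}a_i^{-1}\Bigr)1_{D_I^\circ}.
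\]
For a closed set $F\subset\tilde X$ defined over $A$, the $m_X$-volume of the set of points of $\tilde X(L)$ reducing into $F$ is
\begin{equation}
q^{-n}\sum_I\#(D_I^\circ\cap F)(\mathbb F_q)\prod_{i\in I}\frac{q-1}{q^{a_i}-1}.
\label{denef}
\end{equation}
Indeed, one integrates $\prod|z_i|^{a_i-1}$ over each residue disc, as in \cite{De}.

Fix a point $b\in B(\C)$ and make it a section over $A$. By \eqref{meas} the expressions \eqref{denef} for $f^{-1}(b)\subset\tilde X$ and for $g^{-1}(b)\subset\tilde Y$ agree for every $A\to\mathbb F_q$. After clearing denominators this says that two integral combinations of $A$-schemes have the same point counts. By the theorem of Katz \cite{Kat} they have the same Hodge--Deligne polynomial $E(x,y)$. So the equality remains true with counts replaced by $E$-polynomials and $q$ by $xy$. Letting $x,y\to1$ we get $f_*\sigma_X(b)=g_*\sigma_Y(b)$. The same argument for $F=\mu^{-1}(x)$, where \eqref{denef} equals $q^{-n}$, gives $\mu_*\sigma_X=1_X$. Therefore, for every $k$,
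\[
I_k(1_X)=I_k(\sigma_X)=I_k(f_*\sigma_X)=I_k(g_*\sigma_Y)=I_k(1_Y).\qedhere
\]
\end{proof}

\subsection{The Todd class}

\begin{prop}\label{todd}
For $n\geqslant4$ the varieties $X$ and $Y$ have the same number $c_1^{n-4}\td_4$.
\end{prop}

\begin{proof}
Up to sign this number is $\int_{\tilde X}f^*\Lambda^{n-4}\,\mu^*\td_4(X)$. If $d>4$ it is zero. If $d=4$ it equals $\deg(\Lambda^{n-4})\,\chi(\Oc_{X_b})$ for general $b$, since $X_b$ has trivial normal bundle. By Orlov's theorem \cite{Or}, which holds over any field, the equivalence of generic fibres and its inverse have kernels. After shrinking $B^\circ$ these extend to mutually inverse kernels on $X^\circ\times_{B^\circ}Y^\circ$. So $X_b$ and $Y_b$ are derived equivalent. Derived equivalent fourfolds have the same $h^i(\Oc)$ by \cite{Ab1}, and this settles the case $d=4$.

Let $d\leqslant3$. By Koll\'ar's theorem \cite[Theorem 2.6]{Ko1}, $R^jf_*\omega_{\tilde X}\otimes\omega_B^{-1}$ is the upper canonical extension of the Hodge bundle $F^d$ of the variation $R^{d+j}f_*\Q$ on $B^\circ$. Lemma \ref{vhs} below therefore gives $R^jf_*\omega_{\tilde X}\cong R^jg_*\omega_{\tilde Y}$ for all $j$. Since $R\mu_*\omega_{\tilde X}=\omega_X$, for sufficiently divisible $m$ we have
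\[
\chi(X,\omega_X^{m+1})=\sum_j(-1)^j\chi\bigl(B,R^jf_*\omega_{\tilde X}\otimes\Oc(m\Lambda)\bigr).
\]
The right side depends only on the numerical class of $\Lambda$. So the polynomials $\chi(X,\omega_X^m)$ and $\chi(Y,\omega_Y^m)$ coincide. By the Riemann--Roch theorem the coefficient of $m^{n-4}$ in them is $(-c_1)^{n-4}\td_4/(n-4)!$.
\end{proof}

\begin{lemma}\label{vhs}
If $d\leqslant3$, then after shrinking $B^\circ$ the variations of Hodge structure $R^if_*\Q$ and $R^ig_*\Q$ on $B^\circ$ are isomorphic for every $i$.
\end{lemma}

\begin{proof}
The Mukai vectors of the relative kernels give isomorphisms of variations
\begin{equation}
\bigoplus_iR^{2i+\epsilon}f_*\Q(i)\cong\bigoplus_iR^{2i+\epsilon}g_*\Q(i),\qquad\epsilon=0,1.
\label{par}
\end{equation}
The Picard varieties of the generic fibres are isogenous over $\C(B^\circ)$, by the theorem of Popa and Schnell \cite{PS} in the form valid over any field \cite[Theorem A.1]{Ho}. This gives the assertion for $i=1$, and by the hard Lefschetz theorem for $i=2d-1$. For $i=0$ and $i=2d$ it is clear.

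Polarizable variations form a semisimple category, so we may cancel these summands in \eqref{par}. For $d=2$ this gives the remaining case $i=2$. For $d=3$ the odd part gives $i=3$. By the hard Lefschetz theorem the even part gives $(R^2f_*\Q)^{\oplus2}\cong(R^2g_*\Q)^{\oplus2}$, which settles $i=2$ and $i=4$.
\end{proof}

\end{document}
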